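\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ddc}{dd^c}
\newcommand{\capa}{{\rm cap}}
\newcommand{\FS}{{\rm FS}}
\newcommand{\Ec}{\mathscr{E}}
\newcommand{\Lc}{\mathscr{L}}
\newcommand{\Pc}{\mathscr{P}}
\newcommand{\Qc}{\mathscr{Q}}
\newcommand{\et}{{\tt e}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}

\title{An isoperimetric inequality in pluripotential theory and sharp
exponential estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that complex ellipsoids have the largest volume among the compact
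subsets of $\C^k$ with given transfinite diameter. This yields a
symmetrization principle for the complex Monge-Amp\`ere operator which needs
no invariance assumption. We deduce the sharp Brezis-Merle and
Moser-Trudinger inequalities for plurisubharmonic functions on bounded
domains and a comparison theorem of Talenti type. We also obtain Moser's
inequality at the critical exponent on every projective manifold.
\end{abstract}

\noindent
{\bf Classification AMS 2020:} 32U, 32W20, 37F.

\section{Introduction}

The purpose of this paper is to find the optimal exponential estimates for
plurisubharmonic (p.s.h.) functions of given Monge-Amp\`ere mass or energy.
We show that the extremal case is always the radial one. The reason is an
isoperimetric inequality which, as far as we know, is new in every dimension
$k\geq 2$.

By results of H\"ormander and Skoda \cite{Hormander,Skoda}, if $u$ belongs
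to a compact family of p.s.h. functions, then $e^{-\alpha u}$ is locally
uniformly integrable for some $\alpha>0$. Dinh, Nguy\^en and Sibony
\cite{DNS} extended this property from the Lebesgue measure to
Monge-Amp\`ere measures with H\"older continuous potentials and used it in
the statistical study of holomorphic maps. See \cite{DDGHKZ,DinhNguyen} for
further developments and \cite{Kaufmann,TerziYazici} for explicit exponents.
In K\"ahler-Einstein geometry the value of the constants is decisive
\cite{Aubin,Tian}. Yet, even for the Lebesgue measure, the optimal estimates
have been available only in dimension one or under a symmetry assumption. In
dimension one they come from Schwarz symmetrization. In higher dimension,
Berman and Berndtsson \cite{BBsym} showed that this method works for
$S^1$-invariant functions on the ball, and that it fails on the balanced
domains which are not ellipsoids. We will measure sets by their transfinite
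diameter instead of their volume.

We fix some notation. The operator $\ddc$ is ${i\over\pi}\partial
\overline\partial$, so that $(\ddc\log\|z\|)^k$ is the Dirac mass at $0$.
The Lebesgue measure of $E\subset\C^k$ is denoted by $|E|$, the ball of
center $0$ and radius $r$ by $\B_r$, and $\B:=\B_1$. A {\it complex
ellipsoid} is the image of $\overline\B$ by a complex affine automorphism.
Let $e_1,\ldots,e_N$ be the monomials of degree at most $n$ and let $l_n$ be
the sum of their degrees. The {\it transfinite diameter} of a compact set
$K\subset\C^k$ is
$$\delta(K):=\lim_{n\to\infty}\ \max_{x_1,\ldots,x_N\in K}
|\det(e_i(x_j))|^{1/l_n},$$
see \cite{Zaharjuta}. Put $R(K):=\delta(K)/\delta(\overline\B)$. This is the
radius of the ball which has the same transfinite diameter as $K$. Our first
main result is the following.

\begin{theorem} \label{th_iso}
Every compact subset $K$ of $\C^k$ satisfies
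$$|K|\leq |\B|\, R(K)^{2k}.$$
When $|K|>0$, equality holds if and only if $K$ is the union of a complex
ellipsoid and a pluripolar set.
\end{theorem}

For $k=1$ this is P\'olya's inequality between area and logarithmic capacity
\cite{Polya}. For circled sets it amounts to the Ding-Tian inequality on
$\P^{k-1}$, see Section \ref{section_diameter}.

If $\Omega\subset\C^k$ is a bounded open set, let $R(\Omega)$ be the
supremum of $R(K)$ over the compact sets $K\subset\Omega$ and put
$\Omega^\sharp:=\B_{R(\Omega)}$. The number $R(\Omega)$ is at most the radius
of any ball containing $\Omega$. The {\it capacity} of Bedford and Taylor
\cite{BT82} is
$$\capa(K,\Omega):=\sup\Big\{\int_K(\ddc w)^k,\quad w \mbox{ p.s.h. on }
\Omega,\ 0\leq w\leq 1\Big\}.$$

\begin{corollary} \label{cor_cap}
If $K$ is a compact subset of a bounded open set $\Omega$, then
$$|K|\leq|\Omega^\sharp|\exp\big(-2k\,\capa(K,\Omega)^{-1/k}\big).$$
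Equality holds for concentric balls.
\end{corollary}

Inequalities between volume and capacity are at the basis of Ko\l odziej's
theory \cite{Kolodziej}. The one above was proved in \cite{ACKPZ} with an
additional factor which is unbounded as the capacity tends to $0$.

For a bounded domain $\Omega$, let $\Pc_0(\Omega)$ be the class of
continuous functions on $\overline\Omega$ which are negative and p.s.h. on
$\Omega$ and vanish on the boundary. Our second main result reduces the
integral estimates in this class to problems in one real variable.

\begin{theorem} \label{th_sym}
For every $u$ in $\Pc_0(\Omega)$ there is a radial function $u^\sharp$ in
$\Pc_0(\Omega^\sharp)$, with the same minimum as $u$, such that for all
$t\leq 0$
$$\int_{\{u^\sharp<t\}}(\ddc u^\sharp)^k=\int_{\{u<t\}}(\ddc u)^k
\qquad\mbox{and}\qquad |\{u<t\}|\leq|\{u^\sharp<t\}|.$$
\end{theorem}

In particular, $u$ and $u^\sharp$ have the same {\it mass} and the same {\it
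energy}
$$M(u):=\int_\Omega(\ddc u)^k\qquad\mbox{and}\qquad
\et(u):=\int_\Omega|u|(\ddc u)^k.$$

\begin{corollary} \label{cor_exp}
Let $u$ be a function in $\Pc_0(\Omega)$.
\begin{enumerate}
\item[{\rm (a)}] We have $|\{u<-t\}|\leq|\Omega^\sharp|\exp(-2kt/M(u)^{1/k})$
for $t\geq0$. If $M(u)<k^k$, then
$$\int_\Omega e^{-2u}\leq{|\Omega^\sharp|\over 1-M(u)^{1/k}/k}\cdot$$
\item[{\rm (b)}] If $\et(u)$ is finite, then for a constant $c_k$ depending
only on $k$
$$\int_\Omega\exp\Big(2k{|u|^{1+1/k}\over\et(u)^{1/k}}\Big)\leq
c_k|\Omega^\sharp|.$$
\item[{\rm (c)}] We have
$$\int_\Omega e^{-2u}\leq|\Omega^\sharp|\exp\Big({2\,\et(u)\over(k+1)^{k+1}}
+1+{1\over2}+\cdots+{1\over k}\Big).$$
\end{enumerate}
When $\Omega$ is a ball, the bounds in {\rm (a)}, the exponent $2k$ in
{\rm (b)} and both constants in {\rm (c)} are optimal.
\end{corollary}

For $k=1$ these inequalities go back to Brezis-Merle \cite{BrezisMerle},
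Moser \cite{Moser} and Carleson-Chang \cite{CarlesonChang}. In higher
dimension, the threshold $k^k$ in (a) was found by Demailly \cite{Demailly},
and a bound of order $(k-M(u)^{1/k})^{-k}$ was obtained in \cite{ACKPZ}.
Berman and Berndtsson \cite{BBmt} proved (b) and (c) with an arbitrarily
small loss in the critical constants, see also Cegrell \cite{Cegrell19}.
They obtained the sharp inequalities for $S^1$-invariant functions on the
ball \cite{BBsym,BBmt} and left the general case open. Corollary
\ref{cor_exp} settles it.

We also get a comparison theorem for the Dirichlet problem. If $f\geq0$ is
integrable on $\Omega$, we extend it by $0$ and denote by $f^*$ its radially
decreasing rearrangement on $\C^k$.

\begin{corollary} \label{cor_talenti}
Let $u\in\Pc_0(\Omega)$ be such that $(\ddc u)^k$ is at most $f$ times the
Lebesgue measure. Let
$$v(z):=-\int_{\|z\|}^{R(\Omega)}\Big(\int_{\B_r}f^*\Big)^{1/k}{dr\over r}$$
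be the radial solution on $\Omega^\sharp$ of the Monge-Amp\`ere equation with
density $f^*$ and zero boundary values. Then $u\geq v(0)$ on $\Omega$ and
$|\{u<t\}|\leq|\{v<t\}|$ for all $t\leq0$.
\end{corollary}

So, on a ball, the best constant in Ko\l odziej's uniform estimate
\cite{Kolodziej} is the one for radial functions. Results of this type for
the real Monge-Amp\`ere operator are due to Talenti \cite{Talenti} and Tso
\cite{Tso}. There, the mean width of convex sets plays the role of $R$.

Consider now a compact K\"ahler manifold $(X,\omega)$ of dimension $k$. For a
continuous $\omega$-p.s.h. function $\varphi\leq 0$, put
$\et(\varphi):=\int_X|\varphi|(\omega+\ddc\varphi)^k$.

\begin{theorem} \label{th_proj}
Let $X$ be a projective manifold and $\omega$ any K\"ahler form on $X$. There
is a constant $c>0$ such that every continuous $\omega$-p.s.h. function
$\varphi\leq0$, not identically zero, satisfies
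$$\int_X\exp\Big(2k{|\varphi|^{1+1/k}\over\et(\varphi)^{1/k}}\Big)\omega^k
\leq c\,e^{c\,\et(\varphi)}$$
and, for every $p>0$,
$$\int_Xe^{-2p\varphi}\omega^k\leq c\exp\Big[\Big({2p^{k+1}\over(k+1)^{k+1}}
+c\Big)\et(\varphi)\Big].$$
The exponent $2k$ and the coefficient of $p^{k+1}$ are optimal for every
$(X,\omega)$.
\end{theorem}

An estimate of the second type is the ``hypoth\`ese fondamentale'' of Aubin
\cite{Aubin}. Without the optimal constant, it was proved in \cite{BBmt} for
integral classes and by Di Nezza, Guedj and Lu \cite{DGL} in general. Our
proof uses finite maps onto $\P^k$ and does not cover non-projective
manifolds.

The method has a consequence in dynamics. Let $f$ be a polynomial
endomorphism of $\C^k$ of degree $d\geq2$ which extends holomorphically to
$\P^k$, and let $f_0$ be its homogeneous part of degree $d$. The {\it filled
Julia set} $K_f$ is the set of points with bounded orbit.

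\begin{corollary} \label{cor_julia}
We have $|K_f|\leq|K_{f_0}|$.
\end{corollary}

The main new step is a monotonicity theorem for the volume of the sublevel
sets of p.s.h. functions with logarithmic growth. We prove it in Section
\ref{section_volume}, using Berndtsson's convexity theorem \cite{Berndtsson09}
and the duality argument that Berndtsson and Lempert \cite{BerndtssonLempert}
introduced for the Ohsawa-Takegoshi theorem. It reduces Theorem \ref{th_iso}
to circled sets. The link between transfinite diameter and capacity is made
in Section \ref{section_sym} by following the energy along a family of
envelopes, in the spirit of Berman-Boucksom \cite{BermanBoucksom}. Envelopes
and subextensions were used for non-sharp exponential estimates in
\cite{CKZ,DGL}.

\section{Volume of sublevel sets} \label{section_volume}

Let $\Lc^+$ be the class of p.s.h. functions $V$ on $\C^k$ such that
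$V-\log^+\|z\|$ is bounded. For such a function,
$$\Psi(\tau,z):=V(z/\tau)+\log|\tau|$$
is p.s.h. on $\C^*\times\C^k$ and differs from $\log\max(|\tau|,\|z\|)$ by a
bounded function. It therefore extends to a p.s.h. function on $\C^{k+1}$.
The {\it Robin function} of $V$ is $\rho_V(z):=\Psi(0,z)$. It satisfies
$\rho_V(\lambda z)=\rho_V(z)+\log|\lambda|$, and $\rho_V-\log\|z\|$ is bounded
outside $0$. Consider the bounded open sets
$$D_t:=\{V<t\}\quad\mbox{for } t\in\R\qquad\mbox{and}\qquad
D_\infty:=\{\rho_V<0\}.$$
For a polynomial $g$ and an integer $d\geq0$, define
$$N_d(g,t):=\min_{\deg p<d}\int_{D_t}|g-p|^2.$$
The minimum is taken over polynomials $p$, and $p=0$ when $d=0$. This section
is devoted to the following result.

\begin{theorem} \label{th_monotone}
The function $t\mapsto e^{-2kt}|D_t|$ is non-decreasing and tends to
$|D_\infty|$ as $t\to+\infty$. Moreover, if $g$ is a homogeneous polynomial
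of degree $d$, then
$$N_d(g,t)\leq e^{2(k+d)t}\int_{D_\infty}|g|^2\qquad\mbox{for all } t\in\R.$$
\end{theorem}

We need the following form of \cite[Theorem 1.1]{Berndtsson09}, see also
\cite{BerndtssonLempert}.

\begin{theorem}[Berndtsson] \label{th_berndtsson}
Let $\phi$ be a smooth p.s.h. function on $\C\times\C^k$. Let $\xi$ be a
non-zero continuous linear form on the space of square integrable holomorphic
functions on $\B_r$. Then the logarithm of the norm of $\xi$ with respect to
the norm $\big(\int_{\B_r}|F|^2e^{-\phi(\tau,\cdot)}\big)^{1/2}$ is a
subharmonic function of $\tau$.
\end{theorem}

\begin{lemma} \label{lemma_monotone}
For every polynomial $g$ and every $d\geq0$, the function $t\mapsto
e^{-2(k+d)t}N_d(g,t)$ is non-decreasing.
\end{lemma}
\proof
Fix $s<t$. We can assume that $N:=N_d(g,s)$ is positive. Suppose first that
$V$ is smooth. Let $h=g-p$ realize the minimum which defines $N$. It is
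orthogonal in $L^2(D_s)$ to the polynomials of degree $<d$. So the linear form
$$\xi(F):=\int_{D_s}F\,\overline h$$
vanishes on these polynomials, and $\xi(g-q)=N$ whenever $\deg q<d$.

Choose a smooth convex function $\chi$ on $\R$ which is zero on
$(-\infty,0]$, positive on $(0,+\infty)$, and such that $\chi(x)/x\to+\infty$
as $x\to+\infty$. For $r$ so large that $\overline D_s\subset\B_r$ and for
$x\in\R$, let $a_r(x)$ be the logarithm of the norm of $\xi$ on the space of
holomorphic functions on $\B_r$ endowed with the norm
$$\Big(\int_{\B_r}|F|^2e^{-\chi(V-x)}\Big)^{1/2}.$$
Theorem \ref{th_berndtsson}, applied to $\phi=\chi(V(z)-{\rm Re}\,\tau)$,
shows that $a_r$ is convex. When $r$ increases, $a_r$ decreases. Let $a$ be
its limit. For every polynomial $q$ of degree $<d$ we have
\begin{equation} \label{eq_dual}
N=\xi(g-q)\leq e^{a(x)}\Big(\int_{\C^k}|g-q|^2e^{-\chi(V-x)}\Big)^{1/2}.
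\end{equation}
The last integral is finite by the growth of $\chi$ and of $V$. Hence $a$ is
a finite convex function on $\R$. Since $\chi(V-s)=0$ on $D_s$, the
Cauchy-Schwarz inequality gives $e^{a(s)}\leq N^{1/2}$.

We now bound $a(x)$ for $x$ large. The sign $\lesssim$ stands for an
inequality up to a factor independent of $x$, $r$ and $F$. As $V$ is in
$\Lc^+$, there is $c>0$ such that $\chi(V-x)=0$ on the ball of radius $ce^x$.
Take $r>ce^x$ and $F$ of norm at most $1$. By the mean value inequality,
$|F|\lesssim e^{-kx}$ on the ball of radius $ce^x/2$. Let $T$ be the sum of
the terms of degree $<d$ in the Taylor series of $F$ at $0$. Cauchy's
estimates give $|F-T|\lesssim e^{-(k+d)x}$ on the fixed bounded set $D_s$.
Therefore
$$|\xi(F)|=|\xi(F-T)|\lesssim e^{-(k+d)x}.$$
Thus the convex function $a(x)+(k+d)x$ is bounded from above near $+\infty$.
Such a function is non-increasing on $\R$. For $x>s$ we obtain
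$e^{a(x)}\leq N^{1/2}e^{-(k+d)(x-s)}$, and \eqref{eq_dual} becomes
$$N\leq e^{-2(k+d)(x-s)}\int_{\C^k}|g-q|^2e^{-\chi(V-x)}.$$
Take $x<t$, replace $\chi$ with $j\chi$ and let $j\to\infty$. The integral
tends to that of $|g-q|^2$ on $\{V\leq x\}$, which is contained in $D_t$.
Letting $x\to t$ and minimizing in $q$, we get
$$N_d(g,s)\leq e^{-2(k+d)(t-s)}N_d(g,t).$$

In general, convolution provides smooth functions $V_j\in\Lc^+$ which
decrease to $V$. Their sublevel sets increase to $D_s$ and $D_t$. The
corresponding minima converge to $N_d(g,s)$ and $N_d(g,t)$, because they are
taken on a finite-dimensional space on which the limit quadratic forms are
positive definite. So the inequality passes to the limit.
\endproof

\begin{lemma} \label{lemma_limit}
For $t\geq0$ the sets $e^{-t}D_t$ lie in a fixed ball. Their characteristic
functions converge in $L^1$ to that of $D_\infty$ as $t\to+\infty$.
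\end{lemma}
\proof
We have $e^{-t}D_t=\{\Psi(e^{-t},\cdot)<0\}$. Since $\Psi-\log\|z\|$ is
bounded from below, these sets and $D_\infty$ lie in a ball $B$ of center
$0$. The function $\Psi$ is invariant under $(\tau,z)\mapsto
(e^{i\theta}\tau,e^{i\theta}z)$. Hence $\int_B\Psi(\tau,\cdot)$ depends only
on $|\tau|$, and the sub-mean value inequality in $\tau$ gives
$$\int_B\Psi(\tau,\cdot)\geq\int_B\rho_V.$$
On the other hand, $(\Psi(\tau,\cdot)-\rho_V)^+$ tends to $0$ in $L^1(B)$ as
$\tau\to0$, by upper semi-continuity and dominated convergence. It follows
that $\Psi(\tau,\cdot)\to\rho_V$ in $L^1(B)$. By homogeneity, the set
$\{\rho_V=0\}$ has measure zero. The lemma follows.
\endproof

\noindent
{\bf End of the proof of Theorem \ref{th_monotone}.}
The first assertion is given by Lemma \ref{lemma_monotone} with $g=1$, $d=0$
and by Lemma \ref{lemma_limit}. If $g$ is homogeneous of degree $d$ and
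$x>t$, Lemma \ref{lemma_monotone} implies that
$$e^{-2(k+d)t}N_d(g,t)\leq e^{-2(k+d)x}\int_{D_x}|g|^2=\int_{e^{-x}D_x}|g|^2.$$
We let $x\to+\infty$ and use Lemma \ref{lemma_limit} again. \hfill $\square$

\bigskip

\noindent
{\bf Proof of Corollary \ref{cor_julia}.}
The Green function $G:=\lim d^{-n}\log^+\|f^n\|$ belongs to $\Lc^+$ and
vanishes exactly on $K_f$. Its Robin function is $G_0:=\lim
d^{-n}\log\|f_0^n\|$, and $K_{f_0}=\{G_0\leq0\}$, see \cite{BedfordJonsson}.
Theorem \ref{th_monotone} gives $|K_f|\leq|\{G<t\}|\leq e^{2kt}|K_{f_0}|$ for
every $t>0$. \hfill $\square$

\begin{remark} \rm
Theorem \ref{th_monotone} is a complex version of Brunn's theorem on the
sections of symmetric convex bodies. Let $D\subset\C\times\C^k$ be a bounded
balanced pseudoconvex domain. Then $D=\{\Psi<0\}$, where $\Psi$ is associated
as above with some $V\in\Lc^+$. The section of $D$ over $\tau\neq0$ is $\tau
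D_{-\log|\tau|}$ and the section over $0$ is $D_\infty$. So the volume of the
section is a non-increasing function of $|\tau|$. For the Green function with
a pole inside a domain, the behavior of the volume of sublevel sets was
studied by B\l ocki and Zwonek \cite{BlockiZwonek}.
\end{remark}

\section{Transfinite diameter} \label{section_diameter}

We prove here Theorem \ref{th_iso}. The standard facts of pluripotential
theory that we use can be found in \cite{BT82,BT88,GZ}.

Let $\omega_\FS$ be the Fubini-Study form on $\P^m$, with
$\int\omega_\FS^m=1$, and let $\Qc(\P^m)$ be the class of bounded
$\omega_\FS$-p.s.h. functions. For $w$ in this class, put
$\omega_w:=\omega_\FS+\ddc w$ and
$$\Ec(w):={1\over m+1}\sum_{j=0}^m\int_{\P^m}w\,\omega_w^j\wedge
\omega_\FS^{m-j}.$$
This functional is non-decreasing and is continuous along sequences which
decrease to an element of $\Qc(\P^m)$. For $w,w'\in\Qc(\P^m)$ we have
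\begin{equation} \label{eq_cocycle}
\Ec(w')-\Ec(w)={1\over m+1}\sum_{j=0}^m\int(w'-w)\,\omega_{w'}^j\wedge
\omega_w^{m-j}\geq\int(w'-w)\,\omega_{w'}^m.
\end{equation}
The next result says that the minimizers of the Ding functional on $\P^m$ are
the K\"ahler-Einstein metrics. It is due to Ding and Tian \cite{DingTian} for
smooth functions. For bounded functions and for the equality case, which
includes the Bando-Mabuchi theorem, see \cite{BBEGZ,Berndtsson15}. It is
trivial when $m=0$.

\begin{theorem}[Ding-Tian] \label{th_DT}
For every $w\in\Qc(\P^m)$ we have
$$\int_{\P^m}e^{-2(m+1)w}\omega_\FS^m\leq e^{-2(m+1)\Ec(w)}.$$
Equality holds if and only if $w[z]=\log(\|Az\|/\|z\|)$ for some
$A\in{\rm GL}(m+1,\C)$.
\end{theorem}

The map $V\mapsto\widetilde V:=V-{1\over2}\log(1+\|z\|^2)$ identifies $\Lc^+$
with $\Qc(\P^k)$, and $(\ddc V)^k$ with $\omega_{\widetilde V}^k$. Moreover,
$\rho_V-\log\|z\|$ induces a function $r_V\in\Qc(\P^{k-1})$.

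Let $K\subset\C^k$ be a non-pluripolar compact set. Its {\it extremal
function} $V_K$ is the upper semi-continuous regularization of the supremum
of the functions of $\Lc^+$ which are non-positive on $K$. It belongs to
$\Lc^+$ and is non-negative. It vanishes on the interior of $K$, and on $K$
outside a pluripolar set. The measure $(\ddc V_K)^k$ is supported by $K$. We
will use the following two formulas \cite{BermanBoucksom,DeMarcoRumely,Rumely}.
The equality of their right-hand sides also follows from \cite[Theorem
5.5]{BT88}.

\begin{theorem}[Rumely, Berman-Boucksom] \label{th_rumely}
We have
$$\log R(K)=-\Ec(r_{V_K})=-{k+1\over k}\big[\Ec(\widetilde V_K)-
\Ec(\widetilde V_{\overline\B})\big].$$
\end{theorem}

Let $\Omega$ be a non-empty bounded open set and $(K_j)$ an exhaustion of
$\Omega$ by compact sets. The functions $V_{K_j}$ decrease to a non-negative
function $V_\Omega\in\Lc^+$ which vanishes on $\Omega$. Passing to the limit,
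we get
\begin{equation} \label{eq_open}
\log R(\Omega)=-{k+1\over k}\big[\Ec(\widetilde V_\Omega)-
\Ec(\widetilde V_{\overline\B})\big].
\end{equation}

\medskip

\noindent
{\bf End of the proof of Theorem \ref{th_iso}.}
We can assume that $|K|>0$, so $K$ is not pluripolar. We apply Theorem
\ref{th_monotone} to $V:=V_K$. For every $t>0$, the set $D_t$ contains almost
every point of $K$. Letting $t\to0$, we obtain $|K|\leq|D_\infty|$. Polar
coordinates, Theorem \ref{th_DT} for $m=k-1$ and Theorem \ref{th_rumely} then
give
\begin{equation} \label{eq_chain}
|K|\leq|D_\infty|=|\B|\int_{\P^{k-1}}e^{-2kr_V}\omega_\FS^{k-1}\leq
|\B|\,e^{-2k\Ec(r_V)}=|\B|\,R(K)^{2k}.
\end{equation}

Assume that equality holds. Then $|K|=|D_\infty|$, and Theorem \ref{th_DT}
shows that $\rho_V=\log\|Az\|$ for an invertible matrix $A$. We apply Theorem
\ref{th_monotone} with $d=1$ to each component of $Az$ and let $t\to0$. We
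get a point $a\in\C^k$ such that
$$\int_K\|A(z-a)\|^2\leq\int_{D_\infty}\|Az\|^2.$$
Put $q(z):=\|A(z-a)\|^2$ and $E:=\{q\leq1\}$. We have $|K|=|E|$ and
$\int_Kq\leq\int_Eq$. Hence
$$\int_{K\setminus E}(q-1)+\int_{E\setminus K}(1-q)\leq0.$$
So $E\setminus K$ has measure zero. Since $K$ is closed, it contains $E$, and
$V_K\leq V_E$. The function $V_E={1\over2}\log^+q$ has the same Robin
function as $V_K$. By Theorem \ref{th_rumely}, $\Ec(\widetilde
V_E)=\Ec(\widetilde V_K)$. All the terms of the sum in \eqref{eq_cocycle} are
non-negative for this pair, so they vanish. In particular $V_E=V_K$ almost
everywhere for $(\ddc V_K)^k$. The domination principle gives $V_E\leq V_K$
on $\C^k$. Thus $K\setminus E$ is contained in the pluripolar set
$K\cap\{V_K>0\}$.

Conversely, if $K$ is the union of a complex ellipsoid $E$ and a pluripolar
set, then $V_K=V_E$ and both inequalities in \eqref{eq_chain} are equalities.
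\hfill $\square$

\section{Capacity and symmetrization} \label{section_sym}

In this section we obtain Corollary \ref{cor_cap} and Theorem \ref{th_sym}.
For $u,u'\in\Qc(\P^k)$, let $P(u,u')$ denote the largest function of
$\Qc(\P^k)$ below $\min(u,u')$. By \cite[Lemma 3.7]{DDL}, the function
$w=P(u,u')$ satisfies
\begin{equation} \label{eq_rooftop}
\omega_w^k\leq{\bf 1}_{\{w=u\}}\,\omega_u^k+{\bf 1}_{\{w=u'\}}\,\omega_{u'}^k.
\end{equation}
The following lemma will be used again in Section \ref{section_proj}.

\begin{lemma} \label{lemma_envelope}
Let $v\leq u$ be two functions in $\Qc(\P^k)$ and let $K$ be a compact set
which contains the support of $\omega_u^k$. For $t\geq0$ put $w_t:=P(u,v+t)$.
If $\beta$ is a continuous function on $[0,T]$ such that
$\omega_{w_t}^k(K)\leq\beta(t)$ for $0<t\leq T$, then
$$\Ec(u)-\Ec(v)\geq\int_0^T(1-\beta(t))\,dt.$$
\end{lemma}
\proof
The functions $w_t$ increase with $t$, and $v=w_0\leq w_t\leq u$. By
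\eqref{eq_rooftop}, the probability measure $\omega_{w_t}^k$ is carried by
$K\cup\{w_t=v+t\}$. So it gives mass at least $1-\beta(t)$ to $\{w_t=v+t\}$.
If $0\leq s<t$, then $w_t-w_s\geq t-s$ on this set, because $w_s\leq v+s$.
We deduce from \eqref{eq_cocycle} that
$$\Ec(w_t)-\Ec(w_s)\geq\int(w_t-w_s)\,\omega_{w_t}^k\geq(t-s)(1-\beta(t)).$$
Add these inequalities along a subdivision of $[0,T]$ and let its mesh tend
to $0$. Since $\Ec(u)\geq\Ec(w_T)$, the lemma follows.
\endproof

The next proposition is an inequality of Gr\"otzsch type. For $\Omega=\B$ it
refines the inequality of Alexander and Taylor \cite{AlexanderTaylor}, in
which the smaller quantity $\exp(-\sup_\B V_K)$ stands in place of $R(K)$.

\begin{proposition} \label{prop_grotzsch}
If $K$ is a non-pluripolar compact subset of a bounded open set $\Omega$, then
$$\log R(\Omega)-\log R(K)\geq\capa(K,\Omega)^{-1/k}.$$
\end{proposition}
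\proof
The number $\kappa:=\capa(K,\Omega)$ is positive and finite. We apply Lemma
\ref{lemma_envelope} to $u:=\widetilde V_K$ and $v:=\widetilde V_\Omega$. The
function $W_t\in\Lc^+$ which corresponds to $w_t$ satisfies $V_\Omega\leq
W_t\leq V_\Omega+t$. Hence $0\leq W_t\leq t$ on $\Omega$. By definition of
the capacity, we can take $\beta(t)=\kappa t^k$. With $T:=\kappa^{-1/k}$ we
obtain
$$\Ec(\widetilde V_K)-\Ec(\widetilde V_\Omega)\geq T-{\kappa T^{k+1}\over k+1}
={k\over k+1}\,T.$$
We conclude using Theorem \ref{th_rumely} and \eqref{eq_open}.
\endproof

Corollary \ref{cor_cap} is trivial when $K$ is pluripolar. Otherwise it
follows from Theorem \ref{th_iso} and Proposition \ref{prop_grotzsch}. For
the equality case, recall that $\capa(\overline\B_r,\B_R)=(\log(R/r))^{-k}$.

We now construct the radial functions.

\begin{lemma} \label{lemma_radial}
Let $t_0<0$ and $R>0$. Let $m$ be a positive, non-decreasing, left-continuous
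real function on $(t_0,0)$. Then there is a radial function
$v\in\Pc_0(\B_R)$ with minimum $t_0$ such that, for $t_0<t<0$, the set
$\{v<t\}$ is the ball of center $0$ and radius
$$R\exp\Big(-\int_t^0m(s)^{-1/k}ds\Big)$$
and has mass $m(t)$ with respect to $(\ddc v)^k$.
\end{lemma}
\proof
Let $\ell(t)$ be the logarithm of the above radius. The function $\ell$ is
continuous, concave and strictly increasing on $(t_0,0]$, with left
derivative $m^{-1/k}$ on $(t_0,0)$. Its inverse $\chi$ is convex and
increasing. If $\ell$ has a finite limit at $t_0$, we extend $\chi$ by the
constant $t_0$ to the left of this limit. In both cases $\chi$ is a bounded
convex non-decreasing function on $(-\infty,\log R]$. Define
$v(z):=\chi(\log\|z\|)$. The mass of $(\ddc v)^k$ on the open ball of radius
$e^x$ is $\chi'_-(x)^k$, where $\chi'_-$ is the left derivative. For
$x=\ell(t)$ this is $m(t)$.
\endproof

\noindent
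{\bf End of the proof of Theorem \ref{th_sym}.}
Put $t_0:=\min u$. For $t_0<t<0$, the open set $\Omega_t:=\{u<t\}$ is
relatively compact in $\Omega$. So
$$m(t):=\int_{\Omega_t}(\ddc u)^k$$
is finite, non-decreasing and left-continuous.

Let $t_0<a<b<0$ and $K:=\{u\leq a\}$. Consider a p.s.h. function $w$ on
$\Omega_b$ with $0\leq w\leq1$ and a constant $0<\gamma<b-a$. The function
$\psi:=b-\gamma+\gamma w$ satisfies $a<\psi\leq b$. So $K$ is contained in
$\{u<\psi\}$, and $\liminf(u-\psi)\geq0$ at the boundary of $\Omega_b$. The
comparison principle gives
$$\gamma^k\int_K(\ddc w)^k\leq\int_{\{u<\psi\}}(\ddc\psi)^k\leq
\int_{\{u<\psi\}}(\ddc u)^k\leq m(b).$$
Hence $\capa(K,\Omega_b)\leq(b-a)^{-k}m(b)$. As $K$ contains the non-empty
open set $\Omega_a$, we have $m(b)>0$. Proposition \ref{prop_grotzsch}
implies that
$$\log R(\Omega_b)-\log R(\Omega_a)\geq(b-a)\,m(b)^{-1/k}.$$
We add these inequalities along finer and finer subdivisions of an interval
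$[t,t']$ and then let $t'\to0$. Since $R(\Omega_{t'})\leq R(\Omega)$, we get
$$R(\Omega_t)\leq R(\Omega)\exp\Big(-\int_t^0m(s)^{-1/k}ds\Big).$$

Let $u^\sharp$ be the function that Lemma \ref{lemma_radial} associates with
$m$ and $R:=R(\Omega)$. For $t_0<t<0$ it satisfies the required identity, and
$R(\Omega_t)$ is at most the radius of the ball $\{u^\sharp<t\}$. Theorem
\ref{th_iso}, applied to the compact subsets of $\Omega_t$, gives
$|\Omega_t|\leq|\{u^\sharp<t\}|$. For $t\leq t_0$ both sublevel sets are
empty. The case $t=0$ follows by monotone convergence. \hfill $\square$

\section{Exponential estimates} \label{section_exp}

We turn to Corollaries \ref{cor_exp} and \ref{cor_talenti}. By Theorem
\ref{th_sym} and the layer cake formula,
\begin{equation} \label{eq_layer}
\int_\Omega\Phi(u)\leq\int_{\Omega^\sharp}\Phi(u^\sharp)
\end{equation}
for every non-negative, non-increasing, continuous function $\Phi$ on
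$(-\infty,0]$. For radial functions we use two classical inequalities in one
variable, see \cite{Moser} and \cite[Lemma 1]{CarlesonChang}.

\begin{theorem}[Moser, Carleson-Chang] \label{th_moser}
There is a constant $c_k$ with the following property. Let $y$ be a
non-decreasing, locally absolutely continuous function on $[0,+\infty)$ such
that $y(0)=0$ and $0<I:=\int_0^\infty y'(x)^{k+1}dx<+\infty$. Then
$$\int_0^\infty\exp\big(I^{-1/k}y(x)^{1+1/k}-x\big)dx\leq c_k$$
and
$$\int_0^\infty e^{y(x)-x}dx\leq\exp\Big({k^kI\over(k+1)^{k+1}}+1+{1\over2}
+\cdots+{1\over k}\Big).$$
\end{theorem}

\begin{lemma} \label{lemma_moser}
Let $v$ be as in Lemma \ref{lemma_radial}. Then $\et(v)=\int_{t_0}^0m(t)dt$.
If this number is finite, $v$ satisfies the inequalities {\rm (b)} and
{\rm (c)} of Corollary \ref{cor_exp} with $\Omega=\Omega^\sharp=\B_R$.
\end{lemma}
\proof
The formula for $\et(v)$ is Fubini's theorem. Put $x:=2k\log(R/\|z\|)$ and
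write $-2v(z)=y(x)$. The image of the Lebesgue measure of $\B_R$ by $x$ is
$|\B_R|e^{-x}dx$. With the notation of the proof of Lemma \ref{lemma_radial},
we have $y'=\chi'/k$. The change of variable $t=-y/2$ gives
$$I=\int(y')^k\,dy=2k^{-k}\int_{t_0}^0m(t)dt=2k^{-k}\et(v).$$
Hence $I^{-1/k}y^{1+1/k}=2k|v|^{1+1/k}\et(v)^{-1/k}$ and $k^kI=2\,\et(v)$. It
remains to apply Theorem \ref{th_moser}.
\endproof

\noindent
{\bf End of the proof of Corollary \ref{cor_exp}.}
Assertions (b) and (c) follow from \eqref{eq_layer} and Lemma
\ref{lemma_moser}. Assertion (a) is clear if $M(u)=+\infty$. Otherwise, put
$\mu:=M(u)^{1/k}$ and $R:=R(\Omega)$. Since $m\leq\mu^k$, Lemma
\ref{lemma_radial} shows that $u^\sharp\geq\mu\log(\|z\|/R)$. This gives the
bound for $|\{u<-t\}|$. If $\mu<k$, we deduce from \eqref{eq_layer} that
$$\int_\Omega e^{-2u}\leq\int_{\B_R}(\|z\|/R)^{-2\mu}={|\B_R|\over1-\mu/k}\cdot$$

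We check the optimality for $\Omega=\B$. The function
$\max(\mu\log\|z\|,-T)$ has mass $\mu^k$ and energy $\mu^kT$. Letting
$T\to+\infty$, we see that the bounds in (a) and the exponent in (b) cannot
be improved. For (c), consider
$$u_\epsilon:={k+1\over2}\log{\epsilon+\|z\|^2\over\epsilon+1}\cdot$$
A direct computation gives $\int_\B e^{-2u_\epsilon}=|\B|(1+\epsilon^{-1})$
and, as $\epsilon\to0$,
$${2\,\et(u_\epsilon)\over(k+1)^{k+1}}=\int_0^1{x^kdx\over(\epsilon+x)^{k+1}}
=\log(1+\epsilon^{-1})-\Big(1+{1\over2}+\cdots+{1\over k}\Big)+o(1).$$
So the ratio of the two sides of (c) tends to $1$ while the energy tends to
infinity. \hfill $\square$

\bigskip

\noindent
{\bf Proof of Corollary \ref{cor_talenti}.}
Write $u^\sharp=\chi(\log\|z\|)$. Let $r$ be the radius of the ball
$\{u^\sharp<t\}$, where $\min u<t<0$. Since $|\{u<t\}|\leq|\B_r|$, we have
$$\chi'_-(\log r)^k=\int_{\{u<t\}}(\ddc u)^k\leq\int_{\{u<t\}}f\leq
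\int_{\B_r}f^*.$$
For the other radii $r<R(\Omega)$, we have $\chi'_-(\log r)=0$. Integrating
from $\|z\|$ to $R(\Omega)$, we get $u^\sharp\geq v$. Both assertions now
follow from Theorem \ref{th_sym}. \hfill $\square$

\begin{remark} \rm
If $f$ is in $L^p$ with $p>1$ and $q$ is the conjugate exponent, Corollary
\ref{cor_talenti} and H\"older's inequality give the explicit bound
$$\|u\|_\infty\leq{q\over2}\Big(\|f\|_{L^p}|\Omega^\sharp|^{1/q}\Big)^{1/k}.$$
Theorem \ref{th_sym} also preserves all the weighted energies
$\int|u|^p(\ddc u)^k$, so it reduces the Sobolev inequalities for the
Monge-Amp\`ere operator to the radial case. For instance, the infimum of the
Rayleigh quotient $\et(u)/\int|u|^{k+1}$ on $\Pc_0(\Omega)$ is at least its
infimum on $\Pc_0(\Omega^\sharp)$. This is an inequality of Faber-Krahn type.
\end{remark}

\begin{remark} \rm
Let $\Omega$ be hyperconvex. A function in Cegrell's class of finite mass
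(resp. of finite energy) is the decreasing limit of functions in
$\Pc_0(\Omega)$ whose mass (resp. energy) is not larger, see
\cite{Cegrell04,Cegrell19}. By monotone convergence, Corollary \ref{cor_exp}
extends to these classes of unbounded functions.
\end{remark}

\section{Projective manifolds} \label{section_proj}

This last section contains the proof of Theorem \ref{th_proj}. Let $\varphi$
be as in that theorem. Put $t_0:=\min\varphi$ and, for $t_0<t\leq0$,
$$m(t):=\int_{\{\varphi<t\}}(\omega+\ddc\varphi)^k.$$
We have $\et(\varphi)=\int_{t_0}^0m(t)dt$. The following result replaces
Theorem \ref{th_sym}.

\begin{proposition} \label{prop_proj}
The function $m$ is positive. There is a constant $c>0$, depending only on
$(X,\omega)$, such that for $t_0<t<0$
$$\int_{\{\varphi<t\}}\omega^k\leq c\,e^{c\,\et(\varphi)}
\exp\Big(-2k\int_t^0m(s)^{-1/k}ds\Big).$$
\end{proposition}

Let $\pi:X\to\P^k$ be a finite holomorphic map and let $A>0$ be such that
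$\pi^*\omega_\FS\leq A\omega$. If $E\subset\P^k$ is not pluripolar, let $v_E$
be the upper semi-continuous regularization of the supremum of the
$\omega_\FS$-p.s.h. functions which are non-positive on $E$. It is a
non-negative element of $\Qc(\P^k)$ which vanishes on the interior of $E$.
When $E$ is compact, $\omega_{v_E}^k$ is supported by $E$, see \cite{GZ}. As
$\pi$ is an open map, $U_t:=\pi(\{\varphi<t\})$ is open. Put
$F(t):=\Ec(v_{U_t})$ for $t_0<t\leq0$, and note that $F\geq0$.

\begin{lemma} \label{lemma_step}
For $t_0<a<b\leq0$ we have $m(b)>0$ and
$$F(a)-F(b)\geq(b-a)\Big[{k\over k+1}\,m(b)^{-1/k}-A^{k+1}m(b)\Big].$$
\end{lemma}
\proof
Put $\eta:=b-a$ and $K:=\pi(\{\varphi\leq a\})$. Since $U_a\subset K\subset
U_b$, we have $v_{U_b}\leq v_K\leq v_{U_a}$. We will apply Lemma
\ref{lemma_envelope} to $u:=v_K$ and $v:=v_{U_b}$. The envelopes $w_t$
satisfy $0\leq w_t\leq t$ on $U_b$.

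Fix $t>0$ and $0<\gamma<\eta$, and put $\tau:=\max(t,A\eta)$. Define on $X$
$$\psi:=b-\gamma+{\gamma\over\tau}\,w_t\circ\pi.$$
Since $(\gamma/\tau)\pi^*\omega_\FS\leq\omega$, we have
$\omega+\ddc\psi\geq(\gamma/\tau)\pi^*\omega_{w_t}\geq0$. On the open set
$Y:=\{\varphi<b\}$ we have $a<\psi\leq b$, and $\varphi=b$ on its boundary.
So the function $\psi'$, equal to $\max(\varphi,\psi)$ on $Y$ and to
$\varphi$ elsewhere, is $\omega$-p.s.h. on $X$. The set
$\{\varphi<\psi'\}=Y\cap\{\varphi<\psi\}$ contains $\{\varphi\leq a\}$. On
this set, $\psi'$ and $\psi$ have the same Monge-Amp\`ere measure. The
comparison principle gives
$$\Big({\gamma\over\tau}\Big)^k\int_{\{\varphi\leq a\}}(\pi^*\omega_{w_t})^k
\leq\int_{\{\varphi<\psi'\}}(\omega+\ddc\psi')^k
\leq\int_{\{\varphi<\psi'\}}(\omega+\ddc\varphi)^k\leq m(b).$$
The map $\pi$ is an unramified covering outside an analytic set, which these
measures do not charge. Hence the first integral is at least
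$\omega_{w_t}^k(K)$. Letting $\gamma\to\eta$, we see that Lemma
\ref{lemma_envelope} applies with
$$\beta(t):=\max(t,A\eta)^k\,\eta^{-k}m(b).$$
For every $T>0$ we obtain
$$F(a)-F(b)\geq\Ec(v_K)-\Ec(v_{U_b})\geq
T-{T^{k+1}m(b)\over(k+1)\eta^k}-A^{k+1}\eta\,m(b).$$
The left-hand side is finite, so $m(b)>0$. The choice $T=\eta\,m(b)^{-1/k}$
gives the lemma.
\endproof

\noindent
{\bf Proof of Proposition \ref{prop_proj}.}
We add the inequalities of Lemma \ref{lemma_step} along finer and finer
subdivisions of $[t,0]$. Since $F(0)\geq0$, we get
$$F(t)\geq{k\over k+1}\int_t^0m(s)^{-1/k}ds-A^{k+1}\et(\varphi).$$
The function $v_{U_t}$ vanishes on $U_t$. So Theorem \ref{th_DT} on $\P^k$
implies that
$$\int_{\{\varphi<t\}}\pi^*\omega_\FS^k\leq(\deg\pi)\int_{U_t}\omega_\FS^k
\leq(\deg\pi)\,e^{-2(k+1)F(t)}.$$
This is the desired estimate with $\pi^*\omega_\FS^k$ in place of $\omega^k$.

Embed $X$ in a projective space. For each point of $X$, a generic linear
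projection to $\P^k$ is a finite map on $X$ which is unramified at that
point. By compactness, there are finitely many such maps $\pi_i$ for which
$\sum\pi_i^*\omega_\FS^k$ is a volume form. It suffices to add the
corresponding estimates. \hfill $\square$

\bigskip

\noindent
{\bf End of the proof of Theorem \ref{th_proj}.}
Let $v$ be the function that Lemma \ref{lemma_radial} associates with $m$ and
$R=1$. Then $\et(v)=\et(\varphi)$. After increasing $c$, Proposition
\ref{prop_proj} reads
$$\int_{\{\varphi<t\}}\omega^k\leq c\,e^{c\,\et(\varphi)}|\{v<t\}|
\qquad\mbox{for all } t<0.$$
We can also assume that $\int_X\omega^k\leq c|\B|$. The first inequality of
the theorem now follows from the layer cake formula and Lemma
\ref{lemma_moser}. The second one follows from the first and from Young's
inequality
$$2p|\varphi|\leq 2k{|\varphi|^{1+1/k}\over\et(\varphi)^{1/k}}+
{2p^{k+1}\over(k+1)^{k+1}}\,\et(\varphi).$$

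It remains to check the optimality. Let $z$ be local coordinates centered at
a point of $X$. Choose a function $g\leq0$ on $X$, smooth outside this point
and equal to $\log\|z\|$ near it. For $p$ large enough, the functions
$$\varphi_T:={k+1\over p}\max(g,-T)$$
are $\omega$-p.s.h. for all $T>0$. Near the point, the measure
$(\ddc\max(g,-T))^k$ is a probability measure on the sphere $\|z\|=e^{-T}$.
For $j<k$, the mass of $(\ddc\max(g,-T))^j\wedge\omega^{k-j}$ on a small ball
$\B_r$ is $O(r^2)$ uniformly in $T$. Therefore, as $T\to+\infty$,
$$\et(\varphi_T)=\Big({k+1\over p}\Big)^{k+1}T+O(1).$$
Integrating on the ball of radius $e^{-T}$, we see that $\int
e^{-2p\varphi_T}\omega^k$ is at least a positive constant times $e^{2T}$.
Assume that the second inequality of the theorem holds with $\gamma p^{k+1}$
in place of $2p^{k+1}/(k+1)^{k+1}$. Letting $T\to+\infty$ and then
$p\to+\infty$, we get $\gamma\geq2/(k+1)^{k+1}$. By Young's inequality, an
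exponent larger than $2k$ in the first inequality would give a smaller value
of $\gamma$. So this exponent is optimal too. \hfill $\square$

\begin{remark} \rm
In general, the factor $e^{c\,\et(\varphi)}$ in Theorem \ref{th_proj} cannot
be removed. On $(\P^k,\omega_\FS)$ with $k\geq2$, take
$\varphi=\max\big(\log(|z_0|/\|z\|),-T\big)$. Then $\et(\varphi)=T$ and the
set $\{\varphi=-T\}$ has volume at least $e^{-2T}$. So the first integral in
the theorem is at least $e^{2(k-1)T}$.
\end{remark}

\end{document}
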